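\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\renewcommand\labelenumi{(\roman{enumi})}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}\newcommand{\cI}{\mathcal I}\newcommand{\cE}{\mathcal E}
\newcommand{\sx}{\mathsf x}\newcommand{\sy}{\mathsf y}
\newcommand{\sh}{\mathsf h}\newcommand{\sw}{\mathsf w}
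\renewcommand{\Re}{\operatorname{Re}}

\title{Functional equations and meromorphic continuation for general multiple Dirichlet series over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sawin attached a multiple Dirichlet series over $\F_q(T)$ to every symmetric matrix modulo $n$. Sawin and Whitehead found that its symmetries are governed by the Weyl groupoid of a Nichols algebra. Over number fields, continuation to the whole space has been known for ordinary root systems and for a few other examples of small rank.

We transport Sawin's local coefficients to any number field containing the $2n$th roots of unity and prove a functional equation for every reflection. Whenever the Weyl groupoid is finite, we deduce meromorphic continuation to $\C^m$, with at most one simple polar hyperplane for each positive root. This covers all the super and exceptional types in Heckenberger's classification at roots of unity. As an application, we evaluate a mixed moment of quadratic and cubic $L$-functions with a power saving.

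Each reflection is realized by one convolution operator on a metaplectic torus. Eisenstein series show that this operator acts trivially on the global series. A weight argument shows that it carries one set of local coefficients to the next, up to a Jacobi sum Hecke character.
\end{abstract}

\tableofcontents

\section{Introduction}

The coefficients of a multiple Dirichlet series are built from power residue symbols and Gauss sums. Their values at square-free arguments are dictated by the problem at hand, typically a moment of $L$-functions. The difficulty is to choose values at prime powers for which the series has enough functional equations to be continued everywhere.

For ordinary root systems, this was done over number fields by Brubaker, Bump, Chinta, Friedberg, Gunnells, and Hoffstein; see \cite{BBF,CG}. Moments of $L$-functions of characters of order greater than two lead to series outside that theory. These have been constructed one at a time \cite{FHL,Di,BFH}. For instance, the recent evaluation of the second moment in \cite{DIPP} rests on the three-variable series of \cite{Di}.

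Over $\F_q(T)$ there is a uniform construction, due to Sawin \cite{Sa}. Hase-Liu \cite{HL} proved that Sawin's series converge, and that they have a functional equation in each variable in which they resemble a Dirichlet $L$-function. Sawin and Whitehead \cite{SW} obtained these equations and a second kind, modeled on Kubota's series. They identified both kinds with reflections in a Weyl groupoid, and conjectured that every reflection gives a functional equation. They also observed that the local coefficients make sense over any global field, while describing the restriction to $\F_q(T)$ as the main drawback of the method. Our aim is to establish the analytic theory over number fields.

Fix an even integer $n$ and a symmetric $m\times m$ matrix $M$ over $\Z/n\Z$. Let $\Lambda$ be a lattice with basis $E=\{\alpha_1,\dots,\alpha_m\}$, and define a quadratic form $Q\colon\Lambda\to\Z/n\Z$ by
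\[
Q\Big(\sum_i d_i\alpha_i\Big)=\sum_i(M_{i,i}+n/2)d_i^2+\sum_{i<j}M_{i,j}d_id_j .
\]
Put $B(d,d')=Q(d+d')-Q(d)-Q(d')$. We keep $Q$ fixed and vary the basis. Each basis then determines a matrix by the same formula.

\begin{defn}\label{def:refl}
Let $\alpha\in\Lambda$ satisfy $Q(\alpha)\ne0$, and let $h_\alpha$ be the additive order of $Q(\alpha)$. Call $d\in\Lambda$ \emph{ramified} for $\alpha$ if $h_\alpha B(\alpha,d)\ne0$, and in that case put $k(d)=h_\alpha$. Otherwise let $k(d)\in\{1,\dots,h_\alpha\}$ be the solution of
\[
B(\alpha,d)+(k(d)-1)Q(\alpha)=0 .
\]
Put $r(d)=d+(k(d)-1)\alpha$. If $\alpha\in E$, the \emph{reflection} of $E$ at $\alpha$ is the basis $E'=\{-\alpha\}\cup r(E\setminus\{\alpha\})$.

A \emph{root} is an element of a basis obtained from $E$ by repeated reflections. We say that $E$ is of \emph{finite type} if there are finitely many roots and $Q$ vanishes on none of them.
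\end{defn}

These are the reflections of Heckenberger's Weyl groupoid \cite{He1}. The finite types are classified in \cite{He2}: every connected arithmetic root system of rank at least two whose parameters are roots of unity occurs. Besides the ordinary root systems, they include those of the basic classical Lie superalgebras and many exceptional systems.

Let $K$ be a number field containing the $2n$th roots of unity, and let $S$ be a finite set of places as in Subsection \ref{sec:torus}. There we use Sawin's prime power coefficients to define
\[
Z_E(s,\Psi)=\sum_{c_1,\dots,c_m\in(\cO_S\setminus0)/\cO_S^\times}\frac{H_E(c)\Psi(c)}{|c_1|^{s(\alpha_1)}\cdots|c_m|^{s(\alpha_m)}},\qquad s\in\operatorname{Hom}(\Lambda,\C)\cong\C^m .
\]
When $c_1\cdots c_m$ is square-free, $|c_1\cdots c_m|^{1/2}H_E(c)$ is a product of normalized Gauss sums and residue symbols prescribed by $M$. The function $\Psi$ ranges over a space $\cM$ of data at the places of $S$, which allows for congruence conditions and for twists by Hecke characters.

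Our first result holds for every matrix.

\begin{thm}\label{thm:fe}
Let $\alpha\in E$ satisfy $Q(\alpha)\neq0$, and let $E'$ be the reflection of $E$ at $\alpha$. There are an explicit Hecke character $\theta$, built from Jacobi sums, and an explicit meromorphic family $\cR_S(w)$ of operators on $\cM$, such that
\[
Z_E(s,\Psi)=Z_{E'}\big(s,\ \theta_S^{-1}\cR_S(s(\alpha))\Psi\big).
\]
Both sides continue meromorphically to a convex tube that meets both regions of convergence.
\end{thm}

Our main result is the following.

\begin{thm}\label{thm:main}
Suppose that $E$ is of finite type, and let $\Delta^+$ be the set of roots in $\N E$. For every $\Psi\in\cM$, the function
\[
Z_E(s,\Psi)\prod_{\beta\in\Delta^+}\Big(s(\beta)-\frac1{h_\beta}\Big)
\]
extends to an entire function on $\C^m$. It has polynomial growth when $\Re s$ is bounded.
\end{thm}

The proof gives enough uniformity to sieve out the coefficients at prime powers. We carry this out for an exceptional system of rank three. Take $n=6$, and let $\chi_d$ be the Hecke character given by the sextic residue symbol of $d$. Let $\mathcal D$ be the set of square-free $d\in\cO_S$ that are sixth powers at every place of $S$, taken modulo $\cO_S^{\times6}$.

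\begin{thm}\label{thm:moment}
Let $K$ be a number field containing the twelfth roots of unity, and let $S$ be sufficiently large. There is a $\delta>0$ such that, for every non-negative, non-zero $V\in C_c^\infty(\R_{>0})$,
\[
\sum_{d\in\mathcal D}L(\tfrac12,\chi_d^3)\,L(\tfrac12,\chi_d^2)\,V\Big(\frac{|d|}X\Big)=A_1X\log X+A_0X+O(X^{1-\delta}),
\]
with constants $A_1>0$ and $A_0$. In particular, the quadratic and cubic central values are simultaneously non-zero for infinitely many $d\in\mathcal D$.
\end{thm}

Hase-Liu remarks that continuation to all of $\C^m$ may be impossible in general. The same functional equations confirm this, so some finiteness hypothesis is needed already over $\F_q(T)$.

\begin{thm}\label{thm:converse}
Let $q\equiv1\bmod 2n$. Suppose that there are infinitely many roots and that $Q$ vanishes on none of them. Then Sawin's series over $\F_q(T)$ has no meromorphic continuation to $\C^m$.
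\end{thm}

\begin{rem}
The two kinds of reflection treated in \cite{SW} are those with $h_\alpha=2$ and those for which no $d$ is ramified. The remaining reflections involve Gauss sums twisted by a ramified character of a different order. They occur in the proof of Theorem \ref{thm:moment}.
\end{rem}

\begin{rem}
We do not obtain continuation to the Tits cone for infinite root systems. We also make no attempt to compute $\delta$, or to weaken the customary hypothesis on roots of unity.
\end{rem}

The proof has three steps. We regard the coefficients as a function on a metaplectic torus that depends only on $Q$, and we attach to $\alpha$ a convolution operator $\cR$ on this torus. The first step shows, over any global field, that applying $\cR$ at all places leaves a one-variable series unchanged. This is the theory of Kubota's Eisenstein series \cite{KP,BB}, in a form that allows ramified twists. The description of the local operators by integrals of Tate's type is close to the work of Szpruch and of Gao, Shahidi, and Szpruch \cite{Sz,GSS}. On unramified vectors, $\cR$ is a version of the Chinta--Gunnells action \cite{CG}.

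The second step shows that $\cR$ carries the local coefficients for $E$ to those for $E'$. This statement involves only the residue field, so we may prove it over $\F_q(T)$. The idea of playing Sawin's local-to-global axiom against his bound on weights comes from \cite{Wh,SW}. The two sets of coefficients agree up to a product of four Gauss sums. Over $\F_q(T)$ this only rescales the variables. Over a number field it varies with the prime, and Weil's theorem on Jacobi sums is what allows us to absorb it.

The third step applies Bochner's tube theorem, as in \cite{DGH}, along a single chain of reflections from $E$ to $-E$. Convergence is supplied by Hase-Liu's bound on the coefficients.

\section{Preliminaries}

We first collect the results that we quote. We then define the series and compute the reflection operator at a good place.

\subsection{Sawin's coefficients and root systems}

Let $\chi$ be a character of $\F_q^\times$ of order $n$, and write $(f/g)=\chi(\operatorname{Res}(f,g))$. For $d\in\N^m$ put $|d|=\sum d_i$ and $P^d=(P^{d_1},\dots,P^{d_m})$. Sawin \cite[Theorem 1.1]{Sa} constructs a function $a$ on $m$-tuples of monic polynomials with the following properties.
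\begin{itemize}
\item[(A1)] If $\prod f_i$ and $\prod g_i$ are coprime, then $a(fg)=a(f)a(g)\prod_{i\le j}(f_i/g_j)^{M_{i,j}}(g_i/f_j)^{M_{i,j}}$.
\item[(A2)] For each $d$ there are finitely many integers $c_j$ and Weil numbers $\lambda_j$ such that, for every prime $P$,
\[a(P^d)=(P'/P)^{\sum d_iM_{i,i}}\textstyle\sum_jc_j\lambda_j^{\deg P}.\]
Passing to $(\F_{q^e},\chi\circ\mathrm{Nm})$ replaces $\lambda_j$ by $\lambda_j^e$. For $|d|\le1$ the sum over $j$ is $1$.
\item[(A3)] $\sum_{\deg f=d}a(f)=\sum_jc_jq^{|d|}/\overline{\lambda_j}$.
\item[(A4)] $|\lambda_j|\le q^{|d|/2-1}$ if $|d|\ge2$.
\end{itemize}
By \cite[\S5]{HL}, there is a constant $C\ge 1$, depending only on $m$, such that
\begin{equation}\label{eq:HL}
|a(T^d)|\le C^{|d|}q^{|d|/2-1}\qquad(|d|\ge2).
\end{equation}

When $\F_q$ is replaced by $\F_{q^e}$, all our local quantities become sequences of the form $e\mapsto\sum c_j\lambda_j^e$. These sequences form a ring, in which the distinct $\lambda_j$ and their coefficients are uniquely determined. Let $*$ be the $\C$-linear automorphism of this ring that replaces each $\lambda_j$ by $1/\overline{\lambda_j}$. Call an element \emph{small} if every $|\lambda_j|\le q^{-1}$. Comparing absolute values gives
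\begin{equation}\label{eq:small}
\text{if $\xi$ is small and $\xi^*=q\xi$, then $\xi=0$.}
\end{equation}
Here $q$ stands for the sequence $q^e$.

From the theory of Weyl groupoids we need only the existence of a longest element \cite{He1,HY}. If $E$ is of finite type, there are bases $E=E_0,E_1,\dots,E_N=-E$, with $E_l$ the reflection of $E_{l-1}$ at a root $\beta_l$, such that $\beta_1,\dots,\beta_N$ lists $\Delta^+$ without repetition and
\begin{equation}\label{eq:reduced}
-\beta_l\in\N E_j\qquad\text{for all }j\ge l .
\end{equation}

\subsection{The metaplectic torus and the series}\label{sec:torus}

Let $K$ be a global field containing a primitive $2n$th root of unity. Fix an embedding $\mu_n(K)\subset\C^\times$, and let $(\ ,\ )_v$ be the Hilbert symbol of order $n$. Since $-1$ is an $n$th power, $(x,-1)_v=(x,x)_v=1$. Fix a non-trivial character $\psi$ of $\A/K$, and use self-dual measures.

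Let $S$ be a non-empty finite set of places that contains the archimedean places, the places dividing $n$, and those where the conductor of $\psi_v$ is not $\cO_v$. We assume that $\cO_S$ is a principal ideal domain, and write $|c|=\prod_{v\in S}|c|_v$.

For $v\notin S$, fix a uniformizer $\pi$, and let $q_v$ be the size of the residue field. Put
\[
\tau=q_v^{-1/2},\qquad\chi_v(u)=(\pi,u)_v,\qquad g(j)=\tau\sum_{u\in(\cO_v/\pi)^\times}\chi_v(u)^j\psi_v(u/\pi)\quad(j\in\Z/n\Z).
\]
Then $g(0)=-\tau$, and $g(j)g(-j)=1$ for $j\ne0$. Let $\gamma(j)=g(j)$ for $j\neq0$, and let $\gamma(0)=-1$.

Let $\T=\Lambda\otimes\mathbb G_m$, and write $x^\beta$ for $\beta\otimes x$. Choose a bilinear form $D$ on $\Lambda$ with $D(d,d)=Q(d)$. Let $\widetilde\T_v$ be the central extension of $\T(K_v)$ by $\mu_n$ with a section $t\mapsto[t]$ whose cocycle is bimultiplicative and satisfies
\[
[x^\beta][y^{\beta'}]=(x,y)_v^{D(\beta,\beta')}[x^\beta y^{\beta'}].
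\]
Define $\widetilde\T_S$ using the product of the symbols over $S$. A function $f$ is \emph{genuine} if $f(\zeta t)=\zeta^{-1}f(t)$ for $\zeta\in\mu_n$. We abbreviate $f([t])$ to $f(t)$, and put $\rho_\beta(x)f(t)=f([x^\beta]^{-1}t)$.

For $v\notin S$, let $e_d$ be the genuine function that is supported on $\mu_n[\pi^d][\T(\cO_v)]$ and equals $1$ on $[\pi^d][\T(\cO_v)]$. For units $u_j$ and $u$, the cocycle gives
\begin{equation}\label{eq:ed}
e_d\Big(\pi^d\prod_ju_j^{\alpha_j}\Big)=\prod_j\chi_v(u_j)^{D(d,\alpha_j)},\qquad
\rho_\beta(u\pi^j)e_d=\chi_v(u)^{-B(\beta,d)-jQ(\beta)}e_{d+j\beta}.
\end{equation}
Using Sawin's coefficients for the residue field, the character $\chi_v$, and the matrix of $E$, define
\[
H_{E,v}=\sum_{d\in\N E}a(T^d)\prod_i\big(\tau\gamma(Q(\alpha_i))\big)^{d_i}\,e_d,\qquad H_E=\bigotimes_{v\notin S}H_{E,v}.
\]

Let $\omega$ be a unitary character of $\T(K_S)$. If $K$ is a number field, we require $\omega$ to be trivial on the diagonal copy of $\T(\R_{>0})$; this only fixes the imaginary origin of $s$. Let $\cM(\omega)$ be the space of genuine functions $\Psi$ on $\widetilde\T_S$ that are right invariant under $[\T(\cO_S)]$ and satisfy $\Psi([z^n]^{-1}t)=\omega(z)\Psi(t)$. It is finite-dimensional, consists of bounded functions, and is stable under left translation. Let $\cM$ be the sum of these spaces.

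Put $|x^\beta|^s=|x|^{s(\beta)}$ and $\Psi_s(t)=\Psi(t)|t|^{-s}$. If $F=\bigotimes_{v\notin S}F_v$, where each $F_v$ is a series in the $e_d$, put
\[
Z(F,\Psi_s)=\sum_{c\in\T(K)/\T(\cO_S)}F(c)\Psi_s(c),\qquad Z_E(s,\Psi)=Z(H_E,\Psi_s).
\]
The summand is well defined by Hilbert reciprocity. By \eqref{eq:HL}, there is a $\sigma_0\ge1$, depending only on $m$, such that $Z_E$ converges absolutely when $\Re s$ lies in
\[
\mathcal C_E=\{\sigma:\sigma(\beta)>\sigma_0\text{ for all }\beta\in E\}.
\]

\subsection{The reflection operator}

Fix $\alpha\in E$ with $\nu=Q(\alpha)\ne0$, and write $h=h_\alpha$ and $w=s(\alpha)$. At every place define
\[
\Gamma_\beta=\int_{K_v^\times}\rho_\beta(x)\psi_v(x)\frac{dx}{|x|},\qquad\cR=\cR_\alpha=\Gamma_{h\alpha}^{-1}\Gamma_\alpha .
\]
The integrals are understood by analytic continuation, as in Tate's thesis. The map $x\mapsto\rho_{h\alpha}(x)$ is a homomorphism, and it commutes with $\rho_\alpha$. On an eigenvector with character $\eta_v|\cdot|^{hw}$, the operator $\Gamma_{h\alpha}$ is an inverse Tate gamma factor, namely an exponential times $L_v(hw,\eta_v)/L_v(1-hw,\overline\eta_v)$.

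Define $\cR_S(w)$ on $\cM(\omega)$ by $(\prod_{v\in S}\cR_v)\Psi_s=(\cR_S(w)\Psi)_s$.

\begin{lem}\label{lem:RS}
$\cR_S(w)$ is holomorphic for $\Re w<0$, with polynomial growth in closed vertical strips there.
\end{lem}

\begin{proof}
At a finite place, $\Gamma_\alpha$ and $\Gamma_{h\alpha}^{-1}$ are rational in $q_v^{-w}$. Their poles lie on $\Re w=0$ and $\Re w=1/h$ respectively. At a complex place, $\rho_\alpha$ acts on $\Psi$ by a unitary character $\xi$, and $\cR_v$ is an exponential times
\[
\frac{L_v(1-hw,\overline\xi^h)}{L_v(1-w,\overline\xi)}\cdot\frac{L_v(w,\xi)}{L_v(hw,\xi^h)} .
\]
The second quotient is entire. Stirling's formula gives the growth.
\end{proof}

Now let $v\notin S$. By \eqref{eq:ed}, with $b=B(\beta,d)$,
\begin{equation}\label{eq:Gamma}
\Gamma_\beta e_d=\tau g(Q(\beta)-b)\,e_{d-\beta}+(1-\tau^2)\sum_{j\ge0,\ b+jQ(\beta)=0}e_{d+j\beta}.
\end{equation}
Let $Y$ be the shift $e_d\mapsto e_{d+h\alpha}$. We regard $\cR$ as a matrix of rational functions of $Y$. With $k=k(d)$, put
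\[
\phi_d=\frac{e_d+\tau g(k\nu)e_{d+k\alpha}}{1-\tau^2Y}.
\]
If $k=h$ then $\phi_d=e_d$. If $k<h$ then $k(d+k\alpha)=h-k$, and therefore
\begin{equation}\label{eq:inverse}
e_d=\phi_d-\tau g(k\nu)\phi_{d+k\alpha}.
\end{equation}
Let $k'$, $r'$, and $\phi'_d$ be the corresponding objects for $-\alpha$. One checks that $k'(r(d))=k(d)$, so $r'$ is inverse to $r$. As functions, $\phi_d$ is expanded in powers of $Y$, and $\phi_d'$ in powers of $Y^{-1}$.

\begin{lem}\label{lem:R}
Let $b=B(\alpha,d)$. Put $\kappa(d)=g(\nu-b)g(hb)$ if $d$ is ramified, and $\kappa(d)=1$ otherwise. Then
\[\cR\phi_d=\kappa(d)\phi'_{r(d)}.\]
In particular, $\cR_{-\alpha}=\cR_\alpha^{-1}$.
\end{lem}

\begin{proof}
If $d$ is ramified, then $\Gamma_\alpha e_d=\tau g(\nu-b)e_{d-\alpha}$, and $\Gamma_{h\alpha}$ acts by $\tau g(-hb)Y^{-1}$. This gives the formula.

Otherwise, $\Gamma_{h\alpha}$ acts by $(1-\tau^2Y^{-1})/(1-Y)$, and
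\[
\Gamma_\alpha e_d=\tau g(k\nu)e_{d-\alpha}+\frac{1-\tau^2}{1-Y}e_{r(d)} .
\]
For $k=h$ this equals $\Gamma_{h\alpha}e_{r(d)}$. For $k<h$ we also have
\[
\Gamma_\alpha e_{d+k\alpha}=\tau g(-k\nu)e_{r(d)}+\frac{(1-\tau^2)Y}{1-Y}e_{d-\alpha}.
\]
Hence $\Gamma_\alpha\phi_d=(e_{r(d)}+\tau g(k\nu)e_{r(d)-k\alpha})/(1-Y)$, as required. Finally, for ramified $d$ the constant attached to $-\alpha$ and $r(d)$ is $g(b-\nu)g(-hb)=\kappa(d)^{-1}$.
\end{proof}

\subsection{A Jacobi sum character}

For $v\notin S$, define an unramified character $\theta_v$ of $\T(K_v)$ on the basis $E'$ by
\[
\theta_v(\pi^{-\alpha})=1,\qquad\theta_v(\pi^{r(\beta)})=\kappa(\beta)\frac{\gamma(Q(\beta))}{\gamma(Q(r(\beta)))}\quad(\beta\in E\setminus\{\alpha\}).
\]
If $\beta$ is unramified, then $Q(r(\beta))=Q(\beta)$ and the value is $1$. If $\beta$ is ramified and $b=B(\alpha,\beta)$, then $Q(r(\beta))=Q(\beta)+(\nu-b)+hb$. In that case the value has the form
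\begin{equation}\label{eq:four}
\gamma(j_1)\gamma(j_2)\gamma(j_3)\gamma(j_4),\qquad j_1+j_2+j_3+j_4=0,
\end{equation}
with the $j_i$ independent of $v$.

Weil \cite{We} proved that $v\mapsto\prod_i(-\gamma(j_i))$ is a Hecke character of $\Q(\mu_n)$, unramified outside $n$, whenever $\sum j_i=0$. By the Hasse--Davenport relation, the same holds over any number field containing $\mu_n$. Its archimedean components are powers of $z/|z|$. Since the number of factors in \eqref{eq:four} is even, the signs cancel.

Thus, when $K$ is a number field, the $\theta_v$ are components of a unitary character $\theta$ of $\T(\A)/\T(K)$. Multiplication by $\theta_S^{-1}$ preserves $\cM$, and
\begin{equation}\label{eq:twist}
Z\Big(\bigotimes_{v\notin S}\theta_vF_v,\Psi_s\Big)=Z\big(F,(\theta_S^{-1}\Psi)_s\big).
\end{equation}

\section{Relationship between reflections and Eisenstein series}

In this section $K$ is either a number field or $\F_q(T)$. Let $F=\bigotimes_{v\notin S}\phi_{d_v}$, where $d_v=0$ for almost all $v$. Put $\cR F=\bigotimes\kappa(d_v)\phi'_{r(d_v)}$, and choose $c_0\in\T(K)$ with valuation $d_v$ at each $v\notin S$. For $\Psi\in\cM(\omega)$, the function $|c_0|^sZ(F,\Psi_s)$ is a Dirichlet series in $w=s(\alpha)$ alone. It converges for $\Re w>1/2$.

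\begin{prop}\label{prop:rankone}
This series continues meromorphically to $\C$, with the following properties.
\begin{enumerate}
\item $Z(F,\Psi_s)=Z(\cR F,(\cR_S(w)\Psi)_s)$.
\item Its poles are simple and lie on $\Re w=1/h$. If $K=\F_q(T)$, $S=\{\infty\}$, and $\omega=1$, they satisfy $q^{nw}=q^{n/h}$.
\item If $K$ is a number field, its product with $w-1/h$ is entire of finite order.
\end{enumerate}
\end{prop}

We use the general theory of Eisenstein series on covering groups \cite[Chapter IV]{MW}: meromorphic continuation, the functional equation, the Maass--Selberg relation, and the fact that the poles of a Borel Eisenstein series, with their orders, are those of its constant term.

\begin{proof}
Put $f_v(t)=\phi_{d_v}([t^\alpha][c_0])$ for $v\notin S$, and $f_S(t)=\Psi_s([t^\alpha][c_0])$. Let $f$ be their product. Then
\[
Z(F,\Psi_s)=\sum_{t\in K^\times/\cO_S^\times}f(t),\qquad
\Gamma_\alpha f_v(t)=\int(x,t)_v^\nu f_v(t/x)\psi_v(x)\frac{dx}{|x|}.
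\]
By linearity we may assume that $\Psi$ is an eigenfunction of $\rho_{h\alpha}(K_S^\times)$, and that $f\neq0$. Since $\A^\times=K^\times K_S^\times\prod_{v\notin S}\cO_v^\times$, applying $\rho_{h\alpha}(z)$ for $z\in\A^\times$ multiplies the sum by $\eta(z)|z|^{hw}$, where $\eta$ is a unitary Hecke character. Let $\Sigma$ consist of $S$ and the places where $d_v$ is ramified. Outside $\Sigma$, the character $\eta$ is unramified, and $Y$ acts on the sum by $\eta_v(\pi)q_v^{-hw}$.

\textit{Step 1: the intertwining operator.} Let $G$ be the cover of $\mathrm{SL}_2$ with Steinberg symbol $(\ ,\ )^\nu$. Let $\sx(a)$ and $\sy(a)$ be the canonical lifts of the upper and lower unipotent matrices, and let $N=\{\sx(a)\}$. Put
\[\sw(t)=\sx(t)\sy(-1/t)\sx(t),\qquad \sh(t)=\sw(t)\sw(1)^{-1}.\]
Then $\sh(t)\sh(t')=(t,t')^\nu\sh(tt')$. For a function $\Phi$ on $N\backslash G_v$ with $\Phi(\zeta g)=\zeta\Phi(g)$, define
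\[
W\Phi(t)=|t|\int\Phi(\sh(t)^{-1}\sy(a))\psi_v(a)\,da .
\]
Since $\sw(1)^{-1}\sx(b)\in N\sh(b)^{-1}\sy(1/b)$, the intertwining operator is
\begin{equation}\label{eq:I}
\cI_v\Phi(g)=\int\Phi(\sh(b)^{-1}\sy(1/b)g)\,db .
\end{equation}
Using $\sy(1/b)\sh(t)=\sh(t)\sy(t^2/b)$ and then substituting $x=-t^2/b$, we find
\begin{equation}\label{eq:WI}
W\cI_v\Phi(1/t)=\int(b,t)^{-\nu}\,W\Phi(b/t)\,\psi_v(-t^2/b)\frac{db}{|b|}=\Gamma_\alpha W\Phi(-t).
\end{equation}
At a finite place, integrals against $\psi_v$ are taken over large compact open subgroups, on which they stabilize. At a complex place the cover splits, and \eqref{eq:WI} is the usual functional equation of Jacquet's integral \cite[\S6]{JL}.

\textit{Step 2: choice of sections.} Let $v\notin\Sigma$, and put $k=k(d_v)$ and $\varpi=\pi^{k-1}$. The elements $\sx(\varpi^{-1}\cO_v)$ and $\sy(\varpi\cO_v)$ generate a lift $U$ of a maximal compact subgroup. Let $\Phi_v$ be supported on $\mu_hNU$, with value $1$ on $NU$.

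For a unit $u$ we have $(u,\varpi)^\nu\sh(u)\in U$, so $W\Phi_v(u)=|\varpi|\chi_v(u)^{-(k-1)\nu}$. For $|a|>|\varpi|$, the relation $\sy(a)=\sx(1/a)\sw(-1/a)\sx(1/a)$ shows that $\Phi_v(\sh(t)^{-1}\sy(a))$ equals $(t,a)^\nu$ if $|ta|=|\varpi|$, and vanishes otherwise. For $t=u\pi^j$ with $j\geq1$, the resulting Gauss integral vanishes unless $j=k$. In that case
\[
W\Phi_v(u\pi^k)=|\varpi|\,\tau g(k\nu)\chi_v(u)^\nu .
\]
On the other hand, \eqref{eq:ed} gives $e_{d+j\alpha}([(u\pi^j)^\alpha][\pi^d])=\chi_v(u)^{B(\alpha,d)+j\nu}$. After rescaling $\Phi_v$, we therefore have $W\Phi_v=(1-\tau^2Y)f_v$. The Gindikin--Karpelevich formula \cite[\S I.2]{KP} reads
\[
\cI_v\Phi_v=\frac{1-\tau^2Y}{1-Y}\Phi_v',
\]
where $\Phi_v'$ is a multiple of a left translate of $\Phi_v$, and $Y$ denotes the translation that corresponds to our shift under \eqref{eq:WI}. By \eqref{eq:WI} and the proof of Lemma \ref{lem:R},
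\[W\Phi'_v(-1/t)=(1-\tau^2Y^{-1})\cR f_v(t).\]

At the finite places of $\Sigma$, taken together, let $\Phi$ be supported on the big cell, with $\Phi(\sh(t)^{-1}\sy(a))=|t|^{-1}f(t)\xi(a)$. Here $\xi$ is smooth and compactly supported, with $\int\xi\psi=1$. At the complex places $f$ is a multiple of a quasi-character, and we take a standard section that is finite under the maximal compact subgroup. Its transform is $J(w)f$, where $J$ is entire of finite order. We can arrange that $J$ is non-zero at any given point.

\textit{Step 3: the functional equation.} The product $\Phi$ of these sections is left invariant under $\sh(\cO_S^\times)$. Put
\[
\Xi(g)=\sum_{t\in K^\times/\cO_S^\times}\Phi(\sh(t)g),\qquad
\cE(g)=L^\Sigma(1+hw,\eta)\sum_{\delta\in N(K)\sh(K^\times)\backslash\mathrm{SL}_2(K)}\Xi(\delta g).
\]
The first sum is locally finite, and $\cE$ is a finite sum of normalized Borel Eisenstein series. The Bruhat decomposition gives
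\[
\int_{\A/K}\cE(\sy(a))\psi(a)\,da=J(w)Z(F,\Psi_s).
\]
By the functional equation, we may replace $L^\Sigma(1+hw,\eta)\Phi$ by
\begin{equation}\label{eq:dual}
L^\Sigma(hw,\eta)\bigotimes_{v\notin\Sigma}\Phi_v'\otimes\cI_\Sigma\Phi_\Sigma .
\end{equation}
Compute the Fourier coefficient again, using \eqref{eq:WI} and Tate's functional equation
\[L^\Sigma(hw,\eta)=L^\Sigma(1-hw,\overline\eta)\prod_{v\in\Sigma}\Gamma_{h\alpha,v}^{-1}.\]
The result is $J(w)Z(\cR F,(\cR_S(w)\Psi)_s)$. This proves the continuation and (i).

\textit{Step 4: poles.} The constant term of $\cE$ is $L^\Sigma(1+hw,\eta)(\Xi+\cI\Xi)$. Each $\cI_v/L_v(hw,\eta_v)$ is entire. By \eqref{eq:dual}, the constant term therefore has at most simple poles, and only where $\eta|\cdot|^{hw}$ equals $1$ or $|\cdot|$.

We exclude the first case. Suppose that $\eta|\cdot|^{hw_0}=1$, and put $z=h(w-w_0)$. Enlarge $\Sigma$ so that it contains all $v$ with $d_v\ne0$, and let $g\in G_\Sigma$. Then
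\[
\cI\Xi(g)=\frac{\zeta^\Sigma(1-z)}{\zeta^\Sigma(1+z)}\prod_{v\in\Sigma}\frac{\cI_v}{\Gamma_{h\alpha,v}}\ \Xi(g).
\]
The first factor tends to $-1$ as $z\to0$. The pole of \eqref{eq:I} comes from $b\to\infty$, and that of $\Gamma_{h\alpha,v}$ comes from $x\to0$. Comparing them, $\cI_v/\Gamma_{h\alpha,v}$ tends to $h$ times the average of $|b|\,\Xi(\sh(b)^{-1}g)$ over $b\in K_v^\times/K_v^{\times h}$.

The group $K_\Sigma^\times/K_\Sigma^{\times h}$ has order $h^{2|\Sigma|}$. The image of $\cO_\Sigma^\times$ in it has order $h^{|\Sigma|}$ and is its own annihilator under $(\ ,\ )^\nu$. Since $\Xi$ is left invariant under $\sh(\cO_\Sigma^\times)$, the sum over any non-trivial coset of this image vanishes. The trivial coset contributes $h^{|\Sigma|}\Xi(g)$. Hence $\cI\Xi(g)=-\Xi(g)$ at $w_0$. As $\Sigma$ can be taken arbitrarily large, there is no pole at $w_0$.

So poles occur only where $\eta|\cdot|^{hw-1}=1$. Since $\eta(z)^{n/h}=\omega(z^\alpha)$ on $K_S^\times$, this gives (ii). In a number field it forces $w=1/h$. In that case $w-1/h$ times the constant term is entire of finite order. The Maass--Selberg relation gives the same growth for the $L^2$-norm of $(w-1/h)\cE$ on compact sets, and so, by elliptic regularity, for its Fourier coefficient. An entire quotient of entire functions of finite order has finite order. Dividing by $J$ therefore proves (iii).
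\end{proof}

\section{Derivation of the local functional equations}

Fix a place $v\notin S$, and write $H=H_{E,v}$ and $H'=\theta_vH_{E',v}$. For $d\in\Lambda$, let $\bar d\in\Z^{m-1}$ be its vector of coordinates along $E\setminus\{\alpha\}$. By \eqref{eq:inverse}, there are unique expansions
\[
H=\sum_{d\in\N E}p_d\,\phi_d,\qquad H'=\sum_{r(d)\in\N E'}p'_d\,\kappa(d)\phi'_{r(d)} .
\]
We extend $p_d$ and $p_d'$ by zero to all of $\Lambda$.

\begin{prop}\label{prop:local}
We have $p_d=p'_d$ for all $d$. Consequently, only finitely many $p_d$ with given $\bar d$ are non-zero, the part of $H$ with $\bar d=0$ is $\phi_0$, and $\cR H=H'$.
\end{prop}

This statement depends only on the residue field and its characters $\chi_v$ and $u\mapsto\psi_v(u/\pi)$. We prove it for all triples $(\F_q,\chi,\psi_0)$ with $q\equiv1\bmod2n$ at once.

For the rest of the proof, take $K=\F_q(T)$, $S=\{\infty\}$, and $\psi_v(x)=\psi_0(\operatorname{Tr}\operatorname{Res}_vx\,dT)$. Use the monic primes $P$ and $1/T$ as uniformizers. Choose the embedding of $\mu_n$ so that $\chi_P=\chi\circ\mathrm{Nm}$. Each linear prime then realizes the given triple. For a collection $F=\bigotimes F_P$, put
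\[
\cZ(F)=\sum_{c\text{ monic}}F(c)\,x^{\deg c},
\]
where $c$ runs over tuples of quotients of monic polynomials. We identify the monomial $x^d$ with $e_d$.

\subsection{The local-to-global relation}

\begin{lem}\label{lem:ltg}
$\cZ(\bigotimes H_P)=H^*$ and $\cZ(\bigotimes H'_P)=H'^*$.
\end{lem}

\begin{proof}
We have $\psi_P(u/P)=\psi_0(\operatorname{Tr}(u/P'))$. Pellet's formula gives $(P'/P)^{n/2}=(-1)^{\deg P-1}$. By the Hasse--Davenport relation,
\[
\gamma_P(j)=(P'/P)^{j+n/2}\gamma(j)^{\deg P}\qquad\text{for all }j .
\]
Combine this with \eqref{eq:ed}, (A1), (A2), and the reciprocity law $(f/g)=(g/f)$. We obtain
\[
H_E(f)=a(f)\prod_i\big(\tau\gamma(Q(\alpha_i))\big)^{\deg f_i}.
\]
Since $\tau^*=\tau^{-1}$ and $\gamma(j)^*=\gamma(j)$, the first identity is now (A3). By \eqref{eq:four}, $\theta_P$ is the $(\deg P)$th power of its value at a linear prime, and that value is fixed by $*$. The second identity follows in the same way.
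\end{proof}

\subsection{The place at infinity}

\begin{lem}\label{lem:infty}
Let $F=\bigotimes\phi_{d_P}$. There are constants $z_d$, almost all zero, such that
\[
\cZ(F)=\sum_d z_d\,\phi_d^*,\qquad\cZ(\cR F)=\sum_dz_d\,\kappa(d)\phi'^*_{r(d)} .
\]
\end{lem}

\begin{proof}
The coefficient of $x^d$ in $\cZ(F)$ is $Z(F,e_{-d})$, with $e_{-d}$ taken at $\infty$. Apply Proposition \ref{prop:rankone} with $x^d=q^{-s(d)}$, taking for $\Psi$ the sum of the $e_{-d}$ over a class modulo $n\Lambda$. We find that $\cZ(F)$ is obtained from $\cZ(\cR F)$ by the transpose of $\cR_\infty$.

The character $\psi_\infty$ has conductor $T^{-2}\cO_\infty$. Up to a constant coming from the measure, which cancels in $\cR_\infty$, formula \eqref{eq:ed} shows that the transpose of $\Gamma_{\beta,\infty}$ is
\begin{equation}\label{eq:transpose}
e_d\longmapsto\tau g(Q(\beta)+b)\,e_{d+\beta}+(1-\tau^2)\sum_{j\ge2,\ b+jQ(\beta)=0}e_{d+j\beta},\qquad b=B(\beta,d).
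\end{equation}
On the other hand, re-expanding the geometric series in \eqref{eq:Gamma} gives
\[
\Gamma_{-\beta}e_d=\tau g(Q(\beta)+b)\,e_{d+\beta}-(1-\tau^2)\sum_{j\ge1,\ b+jQ(\beta)=0}e_{d+j\beta}.
\]
If $Q(\beta)+b=0$, the total coefficient of $e_{d+\beta}$ here is $-1$. In all cases, \eqref{eq:transpose} is therefore $\tau^2\Gamma_{-\beta}^*$. Taking $\beta=\alpha$ and $\beta=h\alpha$ gives $\cZ(F)=\cR_{-\alpha}^*\cZ(\cR F)$. Equivalently,
\begin{equation}\label{eq:globalfe}
\cZ(\cR F)=\cR^*\cZ(F).
\end{equation}
In particular, both series are rational in $x^\alpha$.

The $\phi_d^*$, with $d$ taken modulo $h\alpha$, form a basis over $\C(Y)$. By \eqref{eq:globalfe} and Lemma \ref{lem:R}, the coordinates of $\cZ(F)$ in this basis are also the coordinates of $\cZ(\cR F)$ in the basis $\kappa(d)\phi'^*_{r(d)}$. By \eqref{eq:inverse} and Proposition \ref{prop:rankone}(ii), their poles in $\C^\times$ lie on $|Y|=q^{-1}$. The same reasoning for $-\alpha$ puts them on $|Y|=q$. Hence the coordinates are Laurent polynomials.
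\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We use induction on $|\bar d|$.

\textit{The case $\bar d=0$.} Apply Lemma \ref{lem:infty} to $F=\bigotimes\phi_0$. The supports of the two series show that $z_d\neq0$ requires $d\in\N\alpha$ and $r(d)\in-\N\alpha$. This forces $d=0$, so $\cZ(\bigotimes\phi_0)=\phi_0^*$.

Suppose that, for some triple, the coefficients of $e_{j\alpha}$ in $H$ and in $\phi_0$ differ by $\xi\ne0$. Take $j$ minimal over all triples. Then $j\geq2$, so $\xi$ is small by (A4). In degree $j\alpha$, the two global series differ only at the $j$th powers of the $q$ linear primes. Lemma \ref{lem:ltg} gives $\xi^*=q\xi$, contradicting \eqref{eq:small}. So this part of $H$ is $\phi_0$. Likewise, this part of $H'$ is $\phi'_0$.

\textit{The inductive step.} Fix $\bar d\neq0$, and let all indices range over the corresponding coset of $\Z\alpha$.

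We first note that $p_d-p'_d$ is small. By (A4) and \eqref{eq:inverse}, $p_d$ is congruent modulo small elements to $\tau\gamma(Q(d))$ if $d\in E$, and to $0$ otherwise. The same holds for $p'_d$, by the definition of $\theta_v$.

For a linear prime $P$, let $F_{P,d}$ be $\phi_d$ at $P$ and $\phi_0$ elsewhere. Write
\[\sum_{\deg P=1}\cZ(F_{P,d})=\sum_{d'}t_{d,d'}\phi_{d'}^*.\]
Then $t_{d,d}=q$. By Lemma \ref{lem:infty} and the supports of its two series, $t_{d,d'}\ne0$ requires $d'\in d+\N\alpha$ and $r(d')\in r(d)-\N\alpha$. If also $d\ne d'$, it follows that $k(d)>k(d')$.

Now expand $\bigotimes H_P$ in products of the $\phi_d$, and keep the terms that contribute to our coset. There are two kinds. The first are the terms $p_dF_{P,d}$ with $P$ linear. In the second, every local factor has smaller $|\bar d|$. By induction, there are finitely many terms of the second kind, and $\cR$ carries them to the corresponding terms of $\bigotimes H'_P$. Lemmas \ref{lem:ltg} and \ref{lem:infty} therefore give
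\[
p_{d'}^*=z_{d'}+\sum_dp_d\,t_{d,d'},\qquad p'^*_{d'}=z_{d'}+\sum_dp'_d\,t_{d,d'},
\]
with the same constants $z_{d'}$ in both. These identities hold over every extension of $\F_q$.

Suppose that some $\xi=p_{d'}-p'_{d'}$ is non-zero, and choose $d'$ with $k(d')$ maximal. Subtracting the two identities gives $\xi^*=q\xi$, again contradicting \eqref{eq:small}.

Thus $p_d=p'_d$. The finiteness follows because
\begin{equation}\label{eq:support}
p_d\neq0\quad\Longrightarrow\quad d\in\N E\ \text{ and }\ r(d)\in\N E'.
\end{equation}
Finally, $\cR H=H'$ by Lemma \ref{lem:R}.
\end{proof}

\subsection{A short verification}

Suppose that $M_{1,1}=0$ and $\alpha=\alpha_1$. Then $h=2$, and $r(\alpha_i)=\alpha_i+\alpha_1$ exactly when $M_{1,i}\ne0$. For such $i$ and $j$, the matrix of $E'$ has entries
\[
M'_{1,i}=-M_{1,i},\qquad M'_{i,i}=M_{i,i}+M_{1,i}+n/2,\qquad M'_{i,j}=M_{i,j}+M_{1,i}+M_{1,j}.
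\]
This is the matrix $M'$ in the functional equation of \cite{HL}.

\section{Meromorphic continuation of multiple Dirichlet series}\label{sec:cont}

Let $K$ be a number field. For the sake of the sieve, we allow the coefficients to be changed at finitely many places. A \emph{modification} of $H_E$ is a product $F=\bigotimes F_v$ in which $F_v=e_{d_v}$ for $v$ in a finite set $\mathcal A$, and $F_v=H_{E,v}$ for all other $v\notin S$. The $d_v\in\Lambda$ are arbitrary. Fix a norm on $\Lambda$, and put $\|F\|=\prod_{v\in\mathcal A}q_v^{1+\|d_v\|}$.

A family of holomorphic functions on a tube, indexed by modifications, is \emph{tempered} if it is $O((\|F\|(1+|s|))^A)$ over each compact subset of the base. The exponent $A$ may depend on that subset.

\begin{lem}\label{lem:bochner}
A tempered family on the tube over a connected open set extends to a tempered family on the tube over its convex hull.
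\end{lem}

\begin{proof}
The extension exists by Bochner's theorem \cite[Theorem 2.5.10]{Ho}. Over a relatively compact connected open subset of the base, the family becomes uniformly bounded after division by $\|F\|^A\prod_i(R+s(\alpha_i))^A$, for large $R$ and $A$. A holomorphic function and its Bochner extension omit the same values. The bound therefore persists over the convex hull of that subset.
\end{proof}

\begin{lem}\label{lem:bridge}
Let $R$ be sufficiently large, and put
\[\mathcal B=\{\sigma:|\sigma(\alpha)|<\sigma_0+1,\ \sigma(\beta)>R\text{ for }\beta\in E\setminus\{\alpha\}\}.\]
As $F$ runs over the modifications of $H_E$, the functions $(w-1/h)Z(F,\Psi_s)$ continue to a tempered family over $\mathcal B$. Over $\mathcal B\cap\mathcal C_{E'}$ we have
\begin{equation}\label{eq:modfe}
Z(F,\Psi_s)=Z(\cR F,(\cR_S(w)\Psi)_s).
\end{equation}
\end{lem}

\begin{proof}
First consider $\bigotimes\phi_{d_v}$. Bound the series trivially on $\Re w=\sigma_0+1$. On $\Re w=-\sigma_0-1$, bound it by Proposition \ref{prop:rankone}(i) and Lemma \ref{lem:RS}. Between these lines, the Phragm\'en--Lindel\"of principle gives
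\[
(w-1/h)\,Z\Big(\bigotimes\phi_{d_v},\Psi_s\Big)\ll(1+|w|)^A\prod_{d_v\neq0}q_v^{A-\Re s(d_v)},
\]
with $A$ and the implied constant independent of the $d_v$.

Now expand each $F_v$ in the $\phi_d$. For $v\in\mathcal A$ there are at most two terms, by \eqref{eq:inverse}. For $v\notin\mathcal A$, Proposition \ref{prop:local} gives $\phi_0$ and terms with $\bar d\neq0$. These have $|d|\le n|\bar d|$ by \eqref{eq:support}, and $|p_d|\le2C^{|d|}$ by \eqref{eq:HL}. For large $R$, the sum of our bounds over all choices of the $d_v$ therefore converges and is tempered. Applying Proposition \ref{prop:rankone}(i) to each term gives \eqref{eq:modfe}.
\end{proof}

\begin{prop}\label{prop:step}
Let $\Omega$ be a convex open set with $\mathcal C_{E'}\subset\Omega\subset\{\sigma(\alpha)<0\}$, and let $P$ be a polynomial. Suppose that, for each $\Psi\in\cM$, the functions $P(s)Z(F',\Psi_s)$ form a tempered family over $\Omega$, as $F'$ runs over the modifications of $H_{E'}$. Then the functions
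\[(w-1/h)P(s)Z(F,\Psi_s)\]
form a tempered family over the convex hull of $\mathcal C_E\cup\Omega$, as $F$ runs over the modifications of $H_E$.
\end{prop}

\begin{proof}
We may assume that $\Psi\in\cM(\omega)$. For $v\notin\mathcal A$, Proposition \ref{prop:local} gives $\cR F_v=\theta_vH_{E',v}$.

For $v\in\mathcal A$, Lemma \ref{lem:R} and \eqref{eq:inverse} express $\cR e_{d_v}$ as $(1-\tau^{2n/h}Y^{-n/h})^{-1}$ times a sum of at most $4n$ functions $e_{d'}$. The coefficients are bounded by $1$, and $\|d'-d_v\|$ is bounded. The central shift $Y^{-n/h}$ multiplies the series by $q_v^{nw}$ and a constant of absolute value one. For $\Re w<0$, the denominator thus becomes a scalar of absolute value at least $1/2$.

By \eqref{eq:twist} and Lemma \ref{lem:RS}, the right side of \eqref{eq:modfe} is now a combination of series $Z(F',\Psi'_s)$, with $\Psi'$ in a fixed finite set. The coefficients are tempered over $\Omega$. The number of terms and the sizes $\|F'\|$ are bounded by a power of $\|F\|$. So $P$ times the right side is tempered over $\Omega$.

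The sets $\mathcal C_E$ and $\Omega$ are disjoint, and each meets $\mathcal B$ in a non-empty convex set. By Lemma \ref{lem:bridge}, our functions glue over $\mathcal C_E\cup\mathcal B\cup\Omega$. Now apply Lemma \ref{lem:bochner}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:fe} and \ref{thm:main}]
Theorem \ref{thm:fe} follows from \eqref{eq:modfe}, \eqref{eq:twist}, and Proposition \ref{prop:local}. The continuation is Proposition \ref{prop:step} with $\Omega=\mathcal C_{E'}$ and $P=1$.

For Theorem \ref{thm:main}, take the chain $E_0,\dots,E_N$ of \eqref{eq:reduced}. Let $\Omega_l$ be the convex hull of $\mathcal C_{E_l}\cup\dots\cup\mathcal C_{E_N}$. By \eqref{eq:reduced}, $\Omega_l\subset\{\sigma(\beta_l)<0\}$ for $l\ge1$. Descending induction on $l$, using Proposition \ref{prop:step}, shows that
\[
Z(F,\Psi_s)\prod_{j>l}\big(s(\beta_j)-1/h_{\beta_j}\big)
\]
is tempered over $\Omega_l$, as $F$ runs over the modifications of $H_{E_l}$. Since $\Omega_0$ contains both $\mathcal C_E$ and $-\mathcal C_E$, it is all of $\R^m$.
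\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
By the proof of Lemma \ref{lem:ltg}, Sawin's series is $\cZ(H_E)$ after a rescaling of the variables. The proof of Lemma \ref{lem:bridge} applies over $\F_q(T)$, with the factor $1-q^{n/h}x^{n\alpha}$ in place of $w-1/h$, and with the maximum principle on an annulus. By \eqref{eq:globalfe}, $\cZ(H_{E'})$ is then a finite sum of translates of $\cZ(H_E)$ by points of the compact torus, with coefficients rational in $x^\alpha$.

Suppose that $\cZ(H_E)$ is meromorphic on $(\C^\times)^m$. Then so are the series of all reflected bases. Given a root $\beta$, take a shortest chain of reflections from $E$ to a basis $E''$ that contains $\beta$ or $-\beta$. After changing sign, say it contains $\beta$. Setting the other variables to zero in $\cZ(H_{E''})$ gives $\phi_0^*$. So this series has a pole along a hypersurface $x^\beta=c$ with $|c|=q^{-1/h_\beta}$.

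No reflection in the chain is at $\pm\beta$, so the rational coefficients are generically regular along such hypersurfaces. Hence $\cZ(H_E)$ also has a pole along one of them. As $\beta$ varies, we obtain infinitely many polar components that meet the compact set $\{q^{-1}\le|x^{\alpha_i}|\le q\}$. This is impossible for a meromorphic function.
\end{proof}

\section{A mixed moment of quadratic and cubic $L$-functions}

We now prove Theorem \ref{thm:moment}. The passage from the full series to its square-free part follows the strategy of \cite{DW,DIPP}.

\subsection{The series}

Let $n=6$ and $E=\{\alpha_0,\alpha_1,\alpha_2\}$, and write $s_i=s(\alpha_i)$. Take
\[
D(\alpha_i,\alpha_i)=3,\qquad D(\alpha_1,\alpha_0)=3,\qquad D(\alpha_2,\alpha_0)=2,
\]
with all other values zero. Write $d_0d_1d_2$ for $\sum d_i\alpha_i$. A computation from Definition \ref{def:refl} shows that reflecting successively at the following roots leads from $E$ to $-E$, and that \eqref{eq:reduced} holds.
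\[
\begin{array}{c|ccccccccccc}
\beta&100&110&211&312&322&423&101&212&111&010&001\\\hline
Q(\beta)&3&3&4&3&3&3&2&5&2&3&3\\
h_\beta&2&2&3&2&2&2&3&6&3&2&2
\end{array}
\]
The results of Section \ref{sec:cont} therefore apply.

Let $y_i$ be $\tau g(3)$ times the shift by $\alpha_i$. Apply Proposition \ref{prop:local} to $\alpha_1$ and to $\alpha_2$. The part of $H_{E,v}$ with a given $d_0$ is then a finite sum, divided by $1-y_1$ if $2\mid d_0$, and by $1-y_2$ if $3\mid d_0$. By \eqref{eq:support}, the parts with $d_0\le1$ add up to
\[
H^\flat_v=\frac{e_0}{(1-y_1)(1-y_2)}+\tau g(3)e_{\alpha_0}.
\]
For $d_0\geq2$, the finite sum is supported on $d_1,d_2\le d_0$. By \eqref{eq:HL}, the absolute values of its coefficients add up to at most $C_1^{d_0}q_v^{-1}$, for an absolute constant $C_1$. We assume that $S$ contains every place with $q_v\le4C_1^2$.

Let $\lambda_v(x)$ be the Weil index of $\psi_v(xy^2)$ divided by that of $\psi_v(y^2)$. It satisfies $\lambda_v(xx')=\lambda_v(x)\lambda_v(x')(x,x')_v^3$, and $\prod_v\lambda_v(x)=1$ for $x\in K^\times$. For $v\notin S$ we have $\lambda_v(u\pi^j)=g(3)^j\chi_v(u)^{3j}$. Consider the genuine function
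\[
[c]\longmapsto\lambda_S(c_0)\lambda_S(c_1)\lambda_S(c_2)\,\mathbf 1(c_0\in K_S^{\times6}),
\]
where $c_0,c_1,c_2$ are the coordinates of $c$. Let $\Psi\in\cM(1)$ be the sum of its right translates by $[\epsilon^{\alpha_0}]$, for $\epsilon\in\cO_S^\times/\cO_S^{\times6}$.

With this choice, the Weil indices cancel all the quadratic Gauss sums. Using \eqref{eq:ed} and summing over $c_1$ and $c_2$, we obtain
\begin{equation}\label{eq:Zmoment}
Z_E(s,\Psi)=\sum_{c}\frac{L^S(\frac12+s_1,\chi_c^3)\,L^S(\frac12+s_2,\chi_c^2)}{|c|^{s_0}}\prod_{v\mid c}P_{v,c}(s_1,s_2).
\end{equation}
Here $c$ runs over $\cO_S\cap K_S^{\times6}$ modulo $\cO_S^{\times6}$, and $\chi_c(x)=\prod_v(x_v,c)_v$. If $v(c)=1$ then $P_{v,c}=q_v^{-1/2}$. If $v(c)\ge2$ then $|P_{v,c}|\le C_1^{v(c)}q_v^{-1}$ for $\Re s_1,\Re s_2\ge0$.

\subsection{Sieving}

For a square-free ideal $\mathfrak a$ of $\cO_S$, let $Z_{\mathfrak a}$ be the part of \eqref{eq:Zmoment} with $\mathfrak a^2\mid c$. Then
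\[
Z^\flat(s):=\sum_{d\in\mathcal D}\frac{L^S(\frac12+s_1,\chi_d^3)\,L^S(\frac12+s_2,\chi_d^2)}{|d|^{1/2+s_0}}=\sum_{\mathfrak a}\mu(\mathfrak a)Z_{\mathfrak a}(s).
\]
Let $s_1$ and $s_2$ lie in a compact subset of $\{z:\Re z\ge0,\ z\neq1/2\}$. Put
\[G_{\mathfrak a}(s)=(s_0-\tfrac12)(s_0+s_1-\tfrac12)Z_{\mathfrak a}(s).\]
We bound this function in two ways.

First, $Z_{\mathfrak a}$ is obtained by using $H_{E,v}-H^\flat_v$ at each $v\mid\mathfrak a$. We can write $H_v^\flat$ over the denominator $(1-y_1^6)(1-y_2^6)$, which acts as a scalar bounded away from zero. So $Z_{\mathfrak a}$ is a combination of modifications whose number, size, and coefficients are bounded by a power of $|\mathfrak a|$. In the table, every root with $d_0\geq1$ other than $100$ and $110$ has $d_0h_\beta\ge3$. By the proof of Theorem \ref{thm:main}, $G_{\mathfrak a}$ is holomorphic for $\Re s_0>1/3$, and
\[
G_{\mathfrak a}(s)\ll\big(|\mathfrak a|(1+|s_0|)\big)^A\qquad(2/5\le\Re s_0\le1).
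\]

Second, we use the large sieve inequalities of \cite{GL} and \cite[Theorem 1.3]{BGL}. For quadratic and cubic residue symbols, with square-free arguments of norms at most $X$ and $N$, they give a large sieve constant $\ll(XN)^\varepsilon(X+N+(XN)^{2/3})$. Write $(c)=\mathfrak c'\mathfrak c''$ with $\mathfrak c'$ square-free, $\mathfrak c''$ square-full, and the two coprime. Let $R$ be the norm of the radical of $\mathfrak c''$. For $|\mathfrak c'|\le X$, the approximate functional equation has length $(XR)^{1/2+\varepsilon}$. The large sieve therefore gives
\[
\sum_{|\mathfrak c'|\le X}\big|L^S(\tfrac12+s_i,\chi_c^j)\big|^2\ll X^{1+\varepsilon}R^{1/2+\varepsilon}\qquad(j=2,3).
\]
Apply the Cauchy--Schwarz inequality in \eqref{eq:Zmoment}. For fixed $\Re s_0>1/2$, each prime dividing $\mathfrak c''$ then contributes at most $\sum_{l\ge2}C_1^lq_v^{-1/2-l/2+\varepsilon}\ll q_v^{-3/2+\varepsilon}$. The series thus converges absolutely there, and
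\[
Z_{\mathfrak a}(s)\ll|\mathfrak a|^{-5/4}.
\]

Interpolate between the lines $\Re s_0=2/5$ and $\Re s_0=1/2+\varepsilon$ by the Phragm\'en--Lindel\"of principle, with $\varepsilon$ small in terms of $A$. We find a $\delta>0$ such that $G=\sum\mu(\mathfrak a)G_{\mathfrak a}$ converges locally uniformly for $\Re s_0>1/2-2\delta$, with polynomial growth in vertical strips. In particular, $Z^\flat(s_0,0,0)$ continues to this half-plane, and its only possible pole is at $s_0=1/2$, of order at most two.

\subsection{The main term}

It remains to show that $G(\frac12,0,0)>0$. For large $\Re s_1$ and $\Re s_2$, expand the two $L$-functions as sums over ideals $\mathfrak b_1$ and $\mathfrak b_2$. The sum over $d$ has a pole at $s_0=1/2$ only if $d\mapsto\chi_d(\mathfrak b_1^3\mathfrak b_2^2)$ is a trivial character. This happens exactly when $\mathfrak b_1=\mathfrak m_1^2$ and $\mathfrak b_2=\mathfrak m_2^3$. Counting the $d\in\mathcal D$ prime to $\mathfrak m_1\mathfrak m_2$ gives
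\[
G(\tfrac12,s_1,s_2)=c_S\,s_1\sum_{\mathfrak m_1,\mathfrak m_2}\frac{\prod_{v\mid\mathfrak m_1\mathfrak m_2}(1+q_v^{-1})^{-1}}{|\mathfrak m_1|^{1+2s_1}|\mathfrak m_2|^{3/2+3s_2}},\qquad c_S>0.
\]
By analytic continuation and continuity, this remains true for $s_2=0$ and small $s_1>0$. The sum is then $\gg1/s_1$. Letting $s_1\to0$ shows that $G(\frac12,0,0)>0$.

Each $\chi_d$ is trivial at the places of $S$, so the omitted Euler factors contribute a positive constant independent of $d$. Mellin inversion and a shift of the contour to $\Re s_0=1/2-\delta$ now prove Theorem \ref{thm:moment}. \qed

\end{document}
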